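\documentclass{amsart}
\numberwithin{equation}{section}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\sd}{\mathsf d}
\newcommand{\st}{\mathsf s}
\newcommand{\eps}{\varepsilon}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[Theorem]{Remark}

\begin{document}

\title[Boundary regularity for the $p(\cdot)$-Stokes system]{Boundary regularity estimates for the $p(\cdot)$-Stokes system with no-slip conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that solutions of the $p(\cdot)$-Stokes system have their natural second order regularity up to a no-slip boundary: the quantity $(\delta^2+|Du|^2)^{(p(\cdot)-2)/4}Du$ belongs to $W^{1,2}(\Omega)$, in every dimension and for every Lipschitz exponent $1<p(\cdot)<\infty$. For constant exponents the pure power law $\delta=0$ is included. Earlier estimates lose integrability in the normal direction, already for constant $p\neq2$. We remove this loss by a blow-up argument, which shows that the normal derivative cannot concentrate near the boundary unless the tangential derivatives do. As consequences, the velocity is $C^{1,\beta}$ up to the boundary in the plane, and it lies in the variable exponent H\"older space $C^{0,1-1/p(\cdot)}(\overline\Omega)$ in dimension three.
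\end{abstract}

\maketitle

\section{Introduction}
Let $\Omega\subset\R^n$,$n\geq2$, be a bounded domain with $C^{2,1}$ boundary. We study the system
\begin{equation}\label{eq}
\begin{cases}
-\dv\cS(x,Du)+\nabla\pi=f,\qquad \dv u=0&\text{in }\Omega,\\
u=0&\text{on }\partial\Omega,
\end{cases}
\end{equation}
where $Du=(\nabla u+\nabla u^T)/2$. For a symmetric matrix $A$ we set
\[
\cS(x,A)=(\delta^2+|A|^2)^{\frac{p(x)-2}{2}}A,\qquad \cV(x,A)=(\delta^2+|A|^2)^{\frac{p(x)-2}{4}}A,
\]
with $\delta\in[0,1]$ and $p:\overline\Omega\to(1,\infty)$ Lipschitz continuous. For constant $p$ this describes slow flows of power law and Carreau fluids. For variable $p$ it is the basic model of an electrorheological fluid \cite{Ru}. Testing \eqref{eq} formally with $\Delta u$ suggests that
\begin{equation}\label{natural}
\cV(\cdot,Du)\in W^{1,2}(\Omega).
\end{equation}
This property is known as the \emph{natural regularity} of the problem. It is, for instance, the assumption on the velocity under which the optimal finite element error estimates of \cite{BBDR} are proved.

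System \eqref{eq} is a principal motivation for the study of PDEs in variable exponent spaces. For linear equations the boundary theory in these spaces is well developed: see \cite{DR,DLR} for Sobolev estimates, and \cite{BG} and the blow-up approach of Vita \cite{Vita} for Schauder estimates. For the nonlinear system, \eqref{natural} is known in the interior \cite{AM,DK,Ru}, and so is $C^{1,\beta}$ regularity in the plane \cite{DER}. At a no-slip boundary the tangential derivatives of $\cV$ can be estimated in $L^2$, but the known bounds for the normal derivative lose integrability. This is the case in the works of M\'alek, Ne\v cas and R\r u\v zi\v cka \cite{MNR}, Beir\~ao da Veiga \cite{BdV}, Beir\~ao da Veiga, Kaplick\'y and R\r u\v zi\v cka \cite{BKR} for $p>2$, and Berselli and R\r u\v zi\v cka \cite{BR1} for $p<2$. The loss has been avoided under perfect slip conditions \cite{KT,MS}, and for the system without pressure and incompressibility \cite{SS,BR2,BR3,BD}. In the plane, $C^{1,\beta}$ solutions up to a no-slip boundary were obtained in \cite{KMS}, with the convective term, under the restrictions $\delta>0$ and $p>3/2$. To our knowledge, for $n\geq3$ and data of arbitrary size, \eqref{natural} has remained open for every constant $p\neq2$.

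The obstruction is easy to describe. Let the boundary be flat, $p$ constant and $f=0$. Write $\nabla'$ for the tangential gradient and $a=(\delta^2+|Du|^2)^{(p-2)/2}$. Solving the equation for the normal derivatives gives
\[
|\nabla\cV|^2\leq c\left(|\nabla'\cV|^2+a|\nabla'\nabla u|^2+a^{-1}|\nabla'\pi|^2\right).
\]
To control the last two terms by the first, one would need Korn's inequality and the pressure estimate with the weight $a$, which is not known to be a Muckenhoupt weight.

We prove \eqref{natural} without estimating these two terms. If $\nabla'\cV$ is negligible at some scale, then the solution is close to a one-dimensional flow. We show that the profiles of such flows are H\"older continuous with an exponent \emph{strictly larger than $1/2$}, which is better than what the $W^{1,2}$ norm gives. This gain can be summed over all scales.

\subsection{Variable exponent spaces}
We write $\underline p=\min p$, $\overline p=\max p$ and $p'=p/(p-1)$. The space $L^{p(\cdot)}(\Omega)$ consists of the functions $g$ with $\int_\Omega|g|^{p(x)}<\infty$, and $W_0^{1,p(\cdot)}(\Omega)$ is the corresponding Sobolev space. A bounded function belongs to $C^{0,\alpha(\cdot)}(\overline\Omega)$ if $|g(x)-g(y)|\leq c|x-y|^{\alpha(x)}$ whenever $|x-y|\leq1$. We use three facts, valid for every Lipschitz exponent $t:\overline\Omega\to(1,\infty)$; see \cite{DHHR}, and \cite{AS} for the third.
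\begin{itemize}
\item[(V1)] If $v\in W^{1,\gamma}_0(\Omega)$ for some $\gamma>1$ and $Dv\in L^{t(\cdot)}(\Omega)$, then $v\in W_0^{1,t(\cdot)}(\Omega)$.
\item[(V2)] Smooth, compactly supported solenoidal fields are dense among the solenoidal fields of $W_0^{1,t(\cdot)}(\Omega)$.
\item[(V3)] If $\min t>n$, then $W^{1,t(\cdot)}(\Omega)\subset C^{0,1-n/t(\cdot)}(\overline\Omega)$.
\end{itemize}
A weak solution of \eqref{eq} is a solenoidal $u\in W_0^{1,p(\cdot)}(\Omega)$ such that $\int_\Omega\cS(x,Du):Dv=\int_\Omega f\cdot v$ for all solenoidal $v\in C_c^\infty(\Omega)$. By (V2) and strict monotonicity it is unique. The pressure is determined up to a constant.

\subsection{Structure of the paper and main results}
Set
\[
p_1=\min\{2,\underline p\},\qquad p_2=\max\{2,\overline p\},\qquad s_0=p_1'.
\]
We always assume that, for some $s\geq s_0$, one of the following holds:
\begin{itemize}
\item[(H1)] $\delta>0$ and $f\in L^s(\Omega)$;
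\item[(H2)] $p\leq2$ is constant, $\delta\geq0$ and $f\in L^s(\Omega)$;
\item[(H3)] $p>2$ is constant, $\delta\geq0$ and $f\in W^{1,s}(\Omega)$.
\end{itemize}
We denote by $\|f\|_s$ the norm of $f$ in the corresponding space. By \emph{the data} we mean $n,\Omega,\underline p,\overline p$, the Lipschitz constant of $p$ and, only under (H1), $\delta$.

\begin{Theorem}\label{teo1}
Let $u$ be the weak solution of \eqref{eq}, with $s=s_0$. Then $\cV(\cdot,Du)\in W^{1,2}(\Omega)$, and its norm is bounded in terms of the data and $\|f\|_{s_0}$. If $p$ is constant, then
\[
\|\cV(\cdot,Du)\|^2_{W^{1,2}(\Omega)}\leq c\left(1+\|f\|_{s_0}^{s_0}\right),
\]
where $c$ depends only on the data.
\end{Theorem}

The estimate behind this theorem is local and scale invariant, so it improves itself.

\begin{Theorem}\label{teo2}
If $s>s_0$, then $\cV(\cdot,Du)\in W^{1,2+\eps}(\Omega)$ for some $\eps>0$ depending only on the data and $s$. If moreover $n=2$, then $u\in C^{1,\beta}(\overline\Omega)$ and $\pi\in C^{0,\beta}(\overline\Omega)$ for some $\beta>0$.
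\end{Theorem}

\begin{Corollary}\label{cor1}
Under {\rm(H1)} we have $u\in W^{2,1}(\Omega)$, $\pi\in W^{1,1}(\Omega)$ and
\[
\int_\Omega(1+|Du|)^{p(x)-2}|\nabla^2u|^2+\int_\Omega(1+|Du|)^{2-p(x)}|\nabla\pi|^2<\infty .
\]
In particular $u\in W^{2,2}(\Omega)$ if $\underline p\geq2$, and $\pi\in W^{1,2}(\Omega)$ if $\overline p\leq2$.
\end{Corollary}

\begin{Corollary}\label{cor2}
Let $n\geq3$. Then $\nabla u\in L^{np(\cdot)/(n-2)}(\Omega)$. If $\underline p>n-2$, which is no restriction when $n=3$, then
\[
u\in C^{0,\alpha(\cdot)}(\overline\Omega),\qquad\alpha(x)=1-\frac{n-2}{p(x)}.
\]
\end{Corollary}

\begin{remark}
The exponent $2$ is the best one valid for all $p$. Indeed, for $\delta=0$ the Poiseuille flow $|x_n|^{p'}e_1$ is a local solution with $f=0$. Its $\cV$ behaves like $|x_n|^{p'/2}$, and $p'/2\to1/2$ as $p\to\infty$. We do not treat the convective term, nor $\delta=0$ with a nonconstant exponent, and we make no claim about continuity of $\nabla u$ when $n\geq3$.
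\end{remark}

In Section \ref{s2} we regularize the problem and prove a Caccioppoli inequality for $\nabla\cV$ up to the boundary, uniformly in the regularization. In Section \ref{s3} we remove the regularization and derive the results above.

Several ingredients come from earlier work. The plan of regularizing and then proving uniform estimates by blow-up follows \cite{Vita}, and this use of scaling goes back to Simon \cite{Sim}. Approximation by operators of quadratic growth is used in \cite{MNR,BR3}, and shifted $N$-functions come from \cite{DE}. Proposition \ref{cacc} adapts the interior inequality of Diening and Kaplick\'y \cite{DK} and the tangential estimates of \cite{BKR,BR1}. The new steps are Propositions \ref{blow} and \ref{bdry}.

\section{Uniform estimates for regularized problems}\label{s2}
Unless otherwise stated, $c$ and $r_0\leq1$ are positive constants depending only on the data, and $\approx$ denotes two-sided bounds with such constants. We write $\av g_U$ for the mean of $g$ over $U$, $x=(x',x_n)$, $\nabla'=(\partial_1,\dots,\partial_{n-1})$, and $B'_r$ for a centered ball of $\R^{n-1}$. The system is invariant under rigid motions, so we may choose orthonormal coordinates freely.

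\subsection{Boundary patches}
Given $z\in\partial\Omega$, take coordinates with origin $z$ and inner normal $e_n$. For $r\leq r_0$ the intersection of $\Omega$ with $B_r'\times(-r,r)$ is the \emph{patch}
\[
U_r=U_r(z)=\{|x'|<r,\ \gamma(x')<x_n<r\},
\]
where $\gamma(0)=0$, $\nabla\gamma(0)=0$ and $\|\gamma\|_{C^{2,1}}\leq c$. The fields
\[
X_i=e_i+\partial_i\gamma\,e_n,\qquad i<n,
\]
are divergence free and tangent to $\partial\Omega$. They satisfy $|X_i-e_i|\leq cr$ in $U_r$.

Let $U$ be a patch $U_r$ or a ball of radius $r$. These are John domains with uniform constants. Let $\psi$ be an $N$-function such that $\psi$ and its conjugate $\psi^*$ satisfy the $\Delta_2$ condition. We use two results of \cite[Section 6]{DRS}, whose constants depend only on $n$, the John constant and the $\Delta_2$ constants. The first is Korn's inequality
\begin{equation}\label{korn}
\int_U\psi(|\nabla v-\av{\nabla v}_U|)\leq c\int_U\psi(|Dv-\av{Dv}_U|).
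\end{equation}
The second states that every $g\in L^\psi(U)$ with zero mean is the divergence of a field $v\in W_0^{1,\psi}(U)$ with $\int_U\psi(|\nabla v|)+\psi(|v|/r)\leq c\int_U\psi(|g|)$. It implies that if $\varpi\in L^{\psi^*}(U)$ has zero mean and $\nabla\varpi=\dv T+h$, then
\begin{equation}\label{necas}
\int_U\psi^*(|\varpi|)\leq c\int_U\big(\psi^*(|T|)+\psi^*(r|h|)\big).
\end{equation}
To see this, let $g=\psi^*(|\varpi|)/\varpi$, so that $\psi(|g|)\leq\psi^*(|\varpi|)$. Test the equation with the field whose divergence is $g-\av g_U$, and use Young's inequality.

We also record two algebraic identities, for vector fields $v$ and symmetric matrices $T,E$:
\begin{gather}
\partial_j\partial_kv_i=\partial_j(Dv)_{ik}+\partial_k(Dv)_{ij}-\partial_i(Dv)_{jk},\label{hess}\\
T:E=\sum_{i,j<n}T_{ij}E_{ij}+T_{nn}E_{nn}+2\sum_{i<n}T_{in}E_{in}.\label{split}
\end{gather}

\subsection{A family of regularized problems}
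For $m\geq1$ let $\delta_m=\max\{\delta,1/m\}$ and
\[
\mu(t)=\left(\frac{\delta_m^2+t^2}{1+t^2/m^2}\right)^{1/2}.
\]
Then $\delta_m\leq\mu\leq m$ and $0\leq t\mu'/\mu\leq1$. Moreover $t/\sqrt2\leq\mu\leq\sqrt2$ for $t\leq1$, and $1/\sqrt2\leq\mu\leq\sqrt2\,t$ for $t\geq1$. For $q\in[\underline p,\overline p]$ and $b\geq0$ define
\begin{gather*}
a_q=\mu^{q-2},\qquad S_q(A)=a_q(|A|)A,\qquad V_q(A)=a_q(|A|)^{1/2}A,\\
\phi_b(t)=\int_0^ta_q(b+\tau)\tau\,d\tau .
\end{gather*}
The dependence of $\phi_b$ on $q$ is not displayed. The function $a_q$ is nondecreasing if $q\geq2$ and nonincreasing if $q\leq2$, and
\begin{equation}\label{index}
(t_2/t_1)^{p_1-2}\leq a_q(t_2)/a_q(t_1)\leq(t_2/t_1)^{p_2-2}\qquad\text{for }0<t_1\leq t_2.
\end{equation}
Hence $S_q$ and $V_q$ are homeomorphisms of the space of symmetric matrices. Also $p_1-1\leq t\phi_b''/\phi_b'\leq p_2-1$, so $\phi_b$ and $\phi_b^*$ satisfy the $\Delta_2$ condition uniformly in $m,q,b$, and
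\[
\phi_b(t)\approx a_q(b+t)t^2\approx\phi_b^*\big(a_q(b+t)t\big).
\]
The following relations are standard consequences of these bounds \cite{DE}:
\begin{equation}\label{equiv}
\begin{aligned}
|S_q(A)-S_q(B)|&\approx a_q(|A|+|B|)|A-B|,\\
|V_q(A)-V_q(B)|^2&\approx a_q(|A|+|B|)|A-B|^2\approx(S_q(A)-S_q(B)):(A-B)\\
&\approx\phi_{|A|}(|A-B|)\approx\phi_{|A|}^*(|S_q(A)-S_q(B)|).
\end{aligned}
\end{equation}

Until the end of this section $(u,\pi)$ denotes the solution of
\begin{equation}\label{reg}
-\dv S+\nabla\pi=f,\quad\dv u=0\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega,
\end{equation}
where
\[
S=S_{p(x)}(Du),\qquad V=V_{p(x)}(Du),\qquad a=a_{p(x)}(|Du|).
\]
For fixed $m$ the operator is Lipschitz and strongly monotone, so there is a unique solution in $W_0^{1,2}(\Omega)\times L^2(\Omega)/\R$. The next lemma is classical (compare \cite{MNR}). We need it only to justify our computations.

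\begin{Lemma}\label{H2}
We have $u\in W^{2,2}(\Omega)$ and $\pi\in W^{1,2}(\Omega)$.
\end{Lemma}
\begin{proof}
In this proof constants may depend on $m$, on the solution and on the cut-off. Fix a patch $U_r$ and $\eta\in C_c^\infty(B'_r\times(-r,r))$. Let $\tau_h$ be the flow of $X_i$ and let $\Delta_hg=(g\circ\tau_h-g)/h$. The map $\tau_h$ preserves the measure and the graph of $\gamma$, and $\nabla\tau_h=I+O(h)$. Testing \eqref{reg} with $\Delta_{-h}\zeta$ gives, for small $h$,
\[
\left|\int\Delta_h(S-\pi I):\nabla\zeta\right|\leq c\|\nabla\zeta\|_{L^2}
\]
for all $\zeta\in W_0^{1,2}(U_r)$ vanishing outside $\operatorname{supp}\eta$.

First take $\zeta=\eta v$, where $v\in W^{1,2}_0(U_r)$ has divergence $\eta\Delta_h\pi-\av{\eta\Delta_h\pi}_{U_r}$. In the terms containing $\nabla\eta$ or the mean, move $\Delta_h$ to the other factor. This gives $\|\eta\Delta_h\pi\|_{L^2}\leq c(1+\|\eta\Delta_hS\|_{L^2})$. Next take $\zeta=\eta^2\Delta_hu$. Then $\nabla\zeta-\eta^2\Delta_h\nabla u$ is $\eta$ times a function bounded in $L^2$, and $\Delta_h\nabla u$ has zero trace as a matrix. Strong monotonicity and Korn's inequality for $\eta\Delta_hu$ show that $\eta\Delta_h\nabla u$ and $\eta\Delta_h\pi$ are bounded in $L^2$. Hence $\partial_{X_i}\nabla u$ and $\partial_{X_i}\pi$ are square integrable near $z$. The same argument with ordinary translations proves the lemma in the interior.

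Finally apply \eqref{split} to $\partial_nS:\partial_nDu$. Since $\dv u=0$, the entries $(\partial_nDu)_{ij}$ with $i,j<n$ and $(\partial_nDu)_{nn}$ are bounded by $c|\nabla'\nabla u|$. By the equation, $|\partial_nS_{in}|\leq c(|\nabla'S|+|\nabla'\pi|+|f|)$ for $i<n$. Strong monotonicity, \eqref{hess} and the equation then give, almost everywhere,
\[
|\nabla^2u|+|\nabla\pi|\leq c\big(|\nabla'\nabla u|+|\nabla'\pi|+|Du|+|f|\big).
\]
Replacing $\partial_i$ by $\partial_{X_i}$ produces an error $cr(|\nabla^2u|+|\nabla\pi|)$, which is absorbed if $r$ is small.
\end{proof}

Distinguishing the cases $|Du|\leq1$ and $|Du|\geq1$, we find
\begin{equation}\label{growth}
\mu(|Du|)^{p(x)}+|Du|^{p_1}+|S|^{p_2'}\leq c(1+|V|^2).
\end{equation}
All lower order terms will be controlled by the function
\[
G=(1+|V|)^{2+\iota}+\begin{cases}|f|^{s_0}&\text{under (H1) or (H2)},\\ |\nabla f|^2&\text{under (H3)},\end{cases}
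\]
where $\iota=0$ if $p$ is constant and $\iota=1/n$ otherwise. We put $H=(|\nabla V|^2+G)^{1/2}$.

\begin{Lemma}\label{point}
Almost everywhere in $\Omega$, and for every vector $X$ with $|X|\leq2$,
\[
a^{1/2}|\nabla^2u|+a^{-1/2}|\nabla S|\leq cH,\qquad c^{-1}|\partial_XV|^2\leq\partial_XS:\partial_XDu+cG .
\]
Under {\rm(H1)} or {\rm(H2)} we also have $a^{-1}|f|^2\leq cG$.
\end{Lemma}
\begin{proof}
The differentials of $S_{p(x)}$ and $V_{p(x)}$ at $Du$ are symmetric, with eigenvalues $\approx a$ and $\approx a^{1/2}$. The explicit dependence on $x$ contributes to $\nabla V$ and to $a^{-1/2}\nabla S$ terms bounded by $|\nabla p||\log\mu||V|$. These vanish if $p$ is constant. Otherwise $\delta>0$, and \eqref{growth} gives
\begin{equation}\label{logmu}
|\log\mu(|Du|)|\leq c\log(e+|V|),
\end{equation}
so they are bounded by $cG^{1/2}$. The first two inequalities follow from the chain rule, \eqref{hess} and Young's inequality. For the last one, $a^{-1}\leq c$ where $p(x)\geq2$. Where $p(x)<2$, we use $\mu^{2-p}|f|^2\leq\mu^p+|f|^{p'}$ and \eqref{growth}.
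\end{proof}

We now freeze the exponent. Let $r\leq r_0$, and let $U$ be a patch $U_r$ or a convex open subset of $\Omega$ of diameter at most $5r$. Given $q\in p(\overline U)$, define a matrix $A$, a number $b$ and a matrix field $B$ by
\begin{equation}\label{frozen}
V_q(A)=\av V_U,\qquad b=|A|,\qquad S_q(B(x))=S(x).
\end{equation}
Set $\tilde f=f$ under (H1) or (H2), and $\tilde f=f-\av f_U$ under (H3). Constant vectors are gradients, so \eqref{reg} holds in $U$ with $\tilde f$ in place of $f$ and with a new pressure $\tilde\pi$. We take $\tilde\pi$ with zero mean.

\begin{Lemma}\label{freeze}
If $r_0$ is small enough, then
\begin{gather}
|V_q(Du)-V|^2+|V_q(B)-V|^2\leq cr^2G\quad\text{a.e. in }U,\label{fr1}\\
\phi_0(b)\leq c\av G_U,\qquad\int_U\phi_b^*(r|\tilde f|)\leq cr^2\int_UG.\label{fr2}
\end{gather}
Under {\rm(H3)} also $\int_U\phi_b^*(r^2|\nabla f|)\leq cr^2\int_UG$.
\end{Lemma}
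\begin{proof}
If $p$ is constant, the left-hand side of \eqref{fr1} vanishes. Otherwise let $\ell=|(p(x)-q)\log\mu(|Du|)|$, so that $\ell\leq cr\log(e+|V|)$ by \eqref{logmu}. The matrices $V$, $V_q(Du)$ and $V_q(B)$ are positive multiples of $Du$. The logarithms of $|V|/|V_q(Du)|$ and $|S_q(B)|/|S_q(Du)|$ are at most $\ell$ in modulus. By \eqref{index}, $\log|V_q|$ is a uniformly Lipschitz function of $\log|S_q|$ along rays. So the left-hand side of \eqref{fr1} is at most $c|V|^2\ell^2e^{c\ell}$, which is at most $cr^2(1+|V|)^{2+1/n}$ for small $r_0$.

Next, $\phi_0(b)\approx|\av V_U|^2\leq\av G_U$. Suppose that $q\leq2$. Then $\phi_b'(t)/t$ is nonincreasing, whence $\phi_b^*(rt)\leq r^2\phi_b^*(t)$. From $\phi_0(t)\leq c\phi_b(t)+\phi_0(b)$ and $t^{p_1}\leq c(1+\phi_0(t))$ we get $\phi_b^*(t)\leq c(\phi_0(b)+1+t^{s_0})$, and \eqref{fr2} follows. If $q>2$ and (H1) holds, then $a_q\geq c^{-1}$, so $\phi_b^*(t)\leq ct^2$ and \eqref{fr2} follows again. Under (H3) we have $\phi_b(t)\geq\phi_0(t)\geq c^{-1}\min\{t^2,t^p\}$. Hence $\phi_b^*(t)\leq c(t^{p'}+t^2)$ and $\phi_b^*(r^2t)\leq cr^2(1+t^2)$. We apply this with $t=|\nabla f|$, and with $t=|\tilde f|/r$ together with Poincar\'e's inequality.
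\end{proof}

\subsection{Interior and tangential estimates}
If $U$ is a patch $U_r$ or a ball of radius $r$ contained in $\Omega$, with $r\leq r_0$, we set
\[
\cE(U)=r^{-2}\int_U|V-\av V_U|^2+\int_UG.
\]

\begin{Proposition}\label{cacc}
For balls $B_r\subset\Omega$,
\begin{equation}\label{int}
\int_{B_{r/2}}|\nabla V|^2\leq c\,\cE(B_r).
\end{equation}
For patches, for $i<n$ and for every $\eps>0$,
\begin{equation}\label{tan}
\int_{U_{r/2}}|\partial_{X_i}V|^2\leq\eps\int_{U_r}|\nabla V|^2+c_\eps\cE(U_r).
\end{equation}
\end{Proposition}
\begin{proof}
We treat both cases together. Let $U$ be the ball or the patch. Let $\eta$ be a cut-off function supported in the ball, respectively in $B'_r\times(-r,r)$, equal to $1$ on the set of half the size, and with $0\leq\eta\leq1$, $|\nabla^j\eta|\leq cr^{-j}$ for $j=1,2$. Let $X=e_k$ with $k\leq n$ for the ball, and $X=X_i$ for the patch. We prove that
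\begin{equation}\label{goal}
\int_U\eta^2|\partial_XV|^2\leq\eps\int_U\eta^2|\nabla V|^2+c_\eps\cE(U).
\end{equation}
This gives \eqref{tan} directly, and \eqref{int} after summing over $k$ and absorbing.

\smallskip\noindent{\bf Step 1: the oscillation of strain and stress.}
Let $q=\max_{\overline U}p$ if this number exceeds $2$, and $q=\min_{\overline U}p$ otherwise. Since $\mu\geq\delta>0$ when $p$ is not constant,
\begin{equation}\label{side}
a\leq c\,a_q(|Du|)\ \text{ if }q>2,\qquad a^{-1}\leq c\,a_q(|Du|)^{-1}\ \text{ if }q\leq2.
\end{equation}
With the notation \eqref{frozen}, put
\begin{gather*}
M=A+\tfrac12\av{\nabla u-\nabla u^T}_U,\qquad W=\nabla u-M,\\
Z=|W|+\av{|W|}_U+rb,\qquad\Sigma=S-S_q(A)-\tilde\pi I .
\end{gather*}
Then $\dv\Sigma=-\tilde f$ and $|Du|\leq b+Z$. By \eqref{equiv} and \eqref{fr1},
\[
\int_U\phi_b(|Du-A|)+\phi_b^*(|S-S_q(A)|)\leq cr^2\cE(U).
\]
We now use \eqref{korn}, Jensen's inequality, the bound $\phi_b(rb)\leq cr^2\phi_0(b)$, \eqref{necas} and \eqref{fr2}. They give
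\begin{equation}\label{osc}
\int_U\phi_b(Z)+\phi_b^*(|\Sigma|)+\phi_b^*(r|\tilde f|)\leq cr^2\cE(U).
\end{equation}

\smallskip\noindent{\bf Step 2: the test function.}
Let $Y=WX$ for the ball and $Y=\partial_Xu$ for the patch. In both cases $\zeta=\eta^2Y$ belongs to $W^{1,2}_0(U)$, and $\nabla Y=\partial_X\nabla u+\nabla u\nabla X$. We claim that
\begin{equation}\label{Y}
|Y|+r|\nabla u|\big(|\nabla X|+|\nabla^2X|\big)\leq cZ .
\end{equation}
This is clear for the ball. For the patch, let $w=\av{|W|}_U$. Since $u$ vanishes on the graph of $\gamma$, the trace and Poincar\'e inequalities for $u-Mx$ give a vector $v_0$ such that the mean of $|M(x',\gamma(x'))+v_0|$ over $B_r'$ is at most $crw$. As $|\gamma|\leq cr^2$, it follows that $|Me_j|\leq c(w+r|M|)$ for all $j<n$. The symmetric part of $M$ is $A$, so $|M|\leq c(b+w+r|M|)$. For small $r_0$ we obtain $|M|\leq c(b+w)$ and $|Me_j|\leq c(w+rb)$, and \eqref{Y} follows.

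Because $\dv X=0$, we have
\[
\int_U\dv\Sigma\cdot\partial_X\zeta=\int_U\partial_X\Sigma:\nabla\zeta-\int_U\Sigma:(\nabla\zeta\nabla X).
\]
This identity holds for $\zeta\in C_c^\infty(U)$ by integration by parts, and for our $\zeta$ by density, since $\Sigma\in W^{1,2}$. Write $\nabla\zeta=\eta^2\partial_X\nabla u+Q$ with $Q=\eta^2\nabla u\nabla X+Y\otimes\nabla\eta^2$. As $\dv u=0$, we have $\partial_X\Sigma:\partial_X\nabla u=\partial_XS:\partial_XDu$. Therefore
\begin{equation}\label{ident}
\int_U\eta^2\partial_XS:\partial_XDu=I+J,
\end{equation}
where
\[
I=-\int_U\tilde f\cdot\partial_X\zeta,\qquad J=-\int_U\partial_X\Sigma:Q+\int_U\Sigma:(\nabla\zeta\nabla X).
\]
By Lemma \ref{point} it suffices to bound $|I|$ and $|J|$ by $\eps\int_U\eta^2H^2+c_\eps\cE(U)$. We shall use that, by \eqref{osc} and Young's inequality,
\begin{equation}\label{young}
r^{-2}\int_U\big(r|\tilde f|+|\Sigma|\big)Z\leq c\,\cE(U).
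\end{equation}

\smallskip\noindent{\bf Step 3: the term $I$.}
Under (H1) or (H2), \eqref{Y} gives $|\partial_X\zeta|\leq c(\eta^2|\nabla^2u|+Z/r)$. Lemma \ref{point} gives $|f||\nabla^2u|\leq cG^{1/2}H$, and we conclude by \eqref{young}. Under (H3) we integrate by parts and get
\[
|I|\leq c\int_U|\nabla f|Z\leq cr^{-2}\int_U\big(\phi_b^*(r^2|\nabla f|)+\phi_b(Z)\big)\leq c\,\cE(U).
\]

\smallskip\noindent{\bf Step 4: the term $J$ when $q>2$.}
We move the derivative from $\zeta$ to $\Sigma$ in the second integral of $J$. Since $\dv X=0$, no derivative of $\nabla X$ survives. By \eqref{Y},
\[
|J|\leq cr^{-1}\int_U\eta|\nabla\Sigma|Z.
\]
From $\nabla\tilde\pi=\dv S+\tilde f$ we get $|\nabla\Sigma|\leq c(a^{1/2}H+|\tilde f|)$. Since $a_q$ is nondecreasing, \eqref{side} gives $aZ^2\leq c\,a_q(b+Z)Z^2\leq c\phi_b(Z)$. We conclude by Young's inequality, \eqref{osc} and \eqref{young}.

\smallskip\noindent{\bf Step 5: the term $J$ when $q\leq2$.}
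We move $\partial_X$ from $\Sigma$ to $Q$ in the first integral of $J$. There is no boundary term, because $X$ is tangent to $\partial\Omega$. By \eqref{Y},
\[
|J|\leq c\int_U|\Sigma|\big(r^{-1}\eta|\nabla^2u|+r^{-2}Z\big)\leq\eps\int_U\eta^2H^2+c_\eps r^{-2}\int_Ua^{-1}|\Sigma|^2+c\,\cE(U).
\]
Now $a_q$ is nonincreasing, so $a^{-1}\leq c/a_q(b+Z)$ by \eqref{side}. Define $t\geq0$ by $|\Sigma|=a_q(b+t)t$. If $t\leq Z$, then $|\Sigma|^2/a_q(b+Z)\leq a_q(b+Z)Z^2$. If $t>Z$, then $|\Sigma|^2/a_q(b+Z)\leq a_q(b+t)t^2$. Thus $a^{-1}|\Sigma|^2\leq c(\phi_b(Z)+\phi_b^*(|\Sigma|))$, and \eqref{osc} completes the proof of \eqref{goal}.
\end{proof}

\subsection{The blow-up argument}
We first normalize the constitutive law around an arbitrary state. Fix $q$, a symmetric matrix $A$ and a number $\Lambda>0$. Let $b=|A|$, and let $\lambda>0$ be the solution of $a_q(b+\lambda)\lambda^2=\Lambda$. For a symmetric matrix $\xi$, define $A_\xi$ by $V_q(A_\xi)=V_q(A)+\sqrt\Lambda\,\xi$, and set
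\begin{equation}\label{maps}
\sd(\xi)=\frac{A_\xi-A}{\lambda},\qquad\st(\xi)=\frac\lambda\Lambda\big(S_q(A_\xi)-S_q(A)\big).
\end{equation}

\begin{Lemma}\label{norm}
Let $\sigma=2(p_1-1)/p_2\in(0,1]$. Uniformly in $m,q,A,\Lambda$,
\begin{gather}
|\xi-\xi'|^2\leq c\,(\st(\xi)-\st(\xi')):(\sd(\xi)-\sd(\xi')),\label{n1}\\
|\sd(\xi)|+|\st(\xi)|\leq c(1+|\xi|)^{2-\sigma},\label{n2}\\
|\sd(\xi)-\sd(\xi')|+|\st(\xi)-\st(\xi')|\leq c_K|\xi-\xi'|^\sigma\qquad\text{if }|\xi|,|\xi'|\leq K.\label{n3}
\end{gather}
\end{Lemma}
\begin{proof}
Inequality \eqref{n1} is contained in \eqref{equiv}. Let $\xi\neq\xi'$, and put $d=|\sd(\xi)-\sd(\xi')|$, $t=|A_\xi|+|A_{\xi'}|$ and $\vartheta=a_q(t)/a_q(b+\lambda)$. By \eqref{equiv},
\[
|\xi-\xi'|^2\approx\vartheta d^2,\qquad|\st(\xi)-\st(\xi')|\approx\vartheta d .
\]
Take first $\xi'=0$, so that $t\approx b+\lambda d$. If $d\leq1$, then \eqref{index} gives $\vartheta d\leq cd^{p_1-1}\leq c$. If $d\geq1$, it gives $c^{-1}d^{p_1}\leq|\xi|^2\leq cd^{p_2}$. Hence $d\leq c|\xi|^{2/p_1}$ and $|\st(\xi)|\approx|\xi|^2/d\leq c|\xi|^{2-2/p_2}$. Both exponents are at most $2-\sigma$, which proves \eqref{n2}.

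Now let $|\xi|,|\xi'|\leq K$. By \eqref{n2} we have $d\leq c_K$ and $t\leq c_K(b+\lambda)$. Since $\lambda d\leq t$, we also have $b+\lambda\leq|A_\xi|+c_K\lambda\leq c_Kt/d$. Then \eqref{index} gives $c_K^{-1}d^{p_2-2}\leq\vartheta\leq c_Kd^{p_1-2}$. Therefore $d\leq c_K|\xi-\xi'|^{2/p_2}$ and $\vartheta d\leq c_Kd^{p_1-1}$, which proves \eqref{n3}.
\end{proof}

For $0<\theta\leq1/4$ consider a box and a thin layer near its bottom,
\[
R_\theta=B_2'\times(\theta/4,2),\qquad L_\theta=B_1'\times(\theta,2\theta).
\]
The next proposition is the main step of the paper. It does not use the boundary condition.

\begin{Proposition}\label{blow}
Let $\kappa=\sigma/(2-\sigma)$. There is a constant $c_0$, depending only on the data, with the following property. For every $\theta\in(0,1/4]$ there is $c_\theta$, depending only on $\theta$ and the data, such that
\begin{equation}\label{decay}
\int_L|\nabla V|^2\leq c_0\theta^\kappa\int_R|\nabla V|^2+c_\theta\int_R\big(|\nabla'V|^2+G\big)
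\end{equation}
whenever $\rho\leq r_0$, $R=x_0+\rho R_\theta\subset\Omega$ and $L=x_0+\rho L_\theta$, in any orthonormal coordinates.
\end{Proposition}
\begin{proof}
{\bf Step 1: the contradiction argument.} The constant $c_0$ will be fixed at the end, independently of $\theta$. Suppose that for some $\theta$ no $c_\theta$ exists. Then for each $k$ there are a regularized problem and a box for which
\begin{equation}\label{contra}
\int_L|\nabla V|^2>c_0\theta^\kappa\int_R|\nabla V|^2+k\int_R\big(|\nabla'V|^2+G\big).
\end{equation}
All the objects in \eqref{contra} depend on $k$, and we omit this from the notation. Put $\Lambda=\rho^{2-n}\int_R|\nabla V|^2>0$. Since $L\subset R$,
\begin{equation}\label{small}
\rho^{2-n}\int_R\big(|\nabla'V|^2+G\big)\leq\Lambda/k .
\end{equation}

\smallskip\noindent{\bf Step 2: the blow-up sequences.}
Choose any $q\in p(\overline R)$. Define $A,b,B,\tilde f$ as in \eqref{frozen} with $U=R$ and $r=\rho$, and let $\lambda,\sd_k,\st_k$ be given by \eqref{maps}. For $y\in R_\theta$ and $x=x_0+\rho y$ set
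\begin{gather*}
\xi_k(y)=\frac{V(x)-\av V_R}{\sqrt\Lambda},\\
\xi_k^1(y)=\frac{V_q(Du(x))-\av V_R}{\sqrt\Lambda},\qquad\xi_k^2(y)=\frac{V_q(B(x))-\av V_R}{\sqrt\Lambda}.
\end{gather*}
The function $\xi_k$ has zero mean, $\int_{R_\theta}|\nabla\xi_k|^2=1$ and $\int_{R_\theta}|\nabla'\xi_k|^2\leq1/k$. Along a subsequence, $\xi_k$ converges in $L^2(R_\theta)$ to a function $\xi=\xi(y_n)$ with zero mean and $\int_{R_\theta}|\nabla\xi|^2\leq1$. In particular $\xi$ is continuous and $|\xi|\leq c(n)$. By \eqref{fr1} and \eqref{small}, $\xi_k^1$ and $\xi_k^2$ also converge to $\xi$ in $L^2(R_\theta)$.

By Lemma \ref{norm} and the Arzel\`a--Ascoli theorem we may assume that $\sd_k\to\sd$ and $\st_k\to\st$ locally uniformly. The limits satisfy \eqref{n1}--\eqref{n3}. Consider the rescaled strain and stress
\[
E_k=\sd_k(\xi_k^1)=\frac{Du(x)-A}\lambda,\qquad T_k=\st_k(\xi_k^2)=\frac\lambda\Lambda\big(S(x)-S_q(A)\big).
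\]
They converge in measure to $E=\sd(\xi)$ and $T=\st(\xi)$. By \eqref{n2} they are bounded in $L^{2/(2-\sigma)}$, so they converge in $L^1(R_\theta)$. The limits are continuous functions of $y_n$ alone, and they are bounded by a constant $c$ independent of $\theta$.

\smallskip\noindent{\bf Step 3: the rescaled equations.}
The matrix $V$ has zero trace, hence so have $\av V_R$, $A$ and $E_k$. Moreover $E_k$ is a symmetric gradient, so it satisfies the Saint-Venant relations
\begin{equation}\label{SV}
\partial_{nn}(E_k)_{ij}+\partial_{ij}(E_k)_{nn}-\partial_{in}(E_k)_{jn}-\partial_{jn}(E_k)_{in}=0
\end{equation}
in distributions. Next, $\dv T_k+f_k$ is a gradient, where $f_k(y)=\rho\lambda\tilde f(x)/\Lambda$. Hence
\begin{equation}\label{curl}
\partial_n(\dv T_k+f_k)_i-\partial_i(\dv T_k+f_k)_n=0 .
\end{equation}
For $0<\eps<1$ we have $\phi_b(\eps\lambda)\leq c\eps^{p_1}\Lambda$. Young's inequality $\eps\lambda\rho|\tilde f|\leq\phi_b(\eps\lambda)+\phi_b^*(\rho|\tilde f|)$, together with \eqref{fr2} and \eqref{small}, gives
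\[
\int_{R_\theta}|f_k|\leq c\eps^{p_1-1}+\frac c{\eps k}.
\]
Thus $f_k\to0$ in $L^1(R_\theta)$.

\smallskip\noindent{\bf Step 4: the limit profile.}
We pass to the limit in \eqref{SV} and \eqref{curl}. Since $E$ and $T$ depend only on $y_n$, we obtain
\[
E_{ij}''=0,\qquad T_{in}''=0\qquad\text{for }i,j<n.
\]
Also $E_{nn}=-\sum_{i<n}E_{ii}$. So $E_{ij}$, $E_{nn}$ and $T_{in}$ are affine on $(\theta/4,2)$. They are bounded by $c$ on this interval, whose length exceeds $1$, so their slopes are bounded by $c$. In each product on the right of \eqref{split}, one of the two factors is among these affine functions. Therefore \eqref{n1} and \eqref{n3} give, for $t,\tau\in(\theta/4,2)$,
\begin{align*}
|\xi(t)-\xi(\tau)|^2&\leq c\,(T(t)-T(\tau)):(E(t)-E(\tau))\\
&\leq c|t-\tau|\big(|T(t)-T(\tau)|+|E(t)-E(\tau)|\big)\\
&\leq c|t-\tau|\,|\xi(t)-\xi(\tau)|^\sigma .
\end{align*}
Since $2/(2-\sigma)=1+\kappa$, this means that
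\begin{equation}\label{gain}
|\xi(t)-\xi(\tau)|^2\leq c|t-\tau|^{1+\kappa},
\end{equation}
with $c$ independent of $\theta$.

\smallskip\noindent{\bf Step 5: conclusion.}
Cover $L$ by balls of radius $\theta\rho/4$ centered in $L$, whose doubles have overlap bounded by $c(n)$. The doubles lie in $x_0+\rho L'\subset R$, where $L'=B_2'\times(\theta/2,5\theta/2)$. Summing \eqref{int} over these balls, rescaling and using \eqref{small}, we get
\[
\int_{L_\theta}|\nabla\xi_k|^2\leq c\theta^{-2}\int_{L'}|\xi_k-\xi(\theta)|^2+\frac ck .
\]
By \eqref{gain}, the limit of the right-hand side is at most $c_1\theta^\kappa$, where $c_1$ depends only on the data. By \eqref{contra}, the left-hand side exceeds $c_0\theta^\kappa$. The choice $c_0=2c_1$ gives a contradiction.
\end{proof}

\subsection{The full gradient at the boundary}
We now add up \eqref{decay} over all positions and scales. Each point lies in a layer for a bounded range of dyadic scales, and in a box for about $\log(1/\theta)$ of them. The factor $\theta^\kappa$ compensates for this logarithm.

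\begin{Proposition}\label{bdry}
For every $\eps>0$ there are $r_\eps,c_\eps>0$, depending only on $\eps$ and the data, such that for all $z\in\partial\Omega$ and $r\leq r_\eps$
\[
\int_{U_r(z)}|\nabla V|^2\leq\eps\int_{U_{8r}(z)}|\nabla V|^2+c_\eps\cE(U_{8r}(z)).
\]
\end{Proposition}
\begin{proof}
Let $\theta\in(0,1/4]$ be chosen later. Take $r$ so small that $8r\leq r_0$ and $|\nabla\gamma|\leq\theta/16$ in $B'_{8r}$. Write $h(x)=x_n-\gamma(x')$. For $y'\in B'_{2r}$ and $0<\rho<r$, let $R$ and $L$ be the box and the layer with $x_0=(y',\gamma(y'))$. Then
\begin{align*}
R&\subset U_{4r}\cap\{|x'-y'|<2\rho,\ \theta\rho/8<h<3\rho\},\\
L&\supset\{|x'-y'|<\rho,\ 9\theta\rho/8<h<15\theta\rho/8\}.
\end{align*}
We integrate \eqref{decay} with respect to the measure $\rho^{-n}dy'd\rho$. If $x\in U_r$ and $h(x)<\theta r$, the set of pairs $(y',\rho)$ with $x\in L$ has measure at least $|B_1'|\log(5/3)$. For any $x$, the set of pairs with $x\in R$ has measure at most $|B_2'|\log(24/\theta)$. Hence
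\begin{equation}\label{sum}
\int_{U_r\cap\{h<\theta r\}}|\nabla V|^2\leq c\,\theta^\kappa\log\frac{24}\theta\int_{U_{4r}}|\nabla V|^2+c_\theta\int_{U_{4r}}\big(|\nabla'V|^2+G\big).
\end{equation}
Fix $\theta$ so that the first coefficient is at most $\eps/2$. In $U_{4r}$ we have $|\partial_iV|\leq|\partial_{X_i}V|+cr|\nabla V|$ for $i<n$. So \eqref{tan} gives, for every $\eps'>0$,
\[
\int_{U_{4r}}|\nabla'V|^2\leq c(\eps'+r^2)\int_{U_{8r}}|\nabla V|^2+c_{\eps'}\cE(U_{8r}).
\]
We choose $\eps'$ and $r_\eps$ so that $c_\theta c(\eps'+r_\eps^2)\leq\eps/2$. This bounds the left-hand side of \eqref{sum} as required.

The remaining set $U_r\cap\{h\geq\theta r\}$ is covered by at most $c_\theta$ balls of radius $\theta r/8$ whose doubles lie in $U_{8r}$. By \eqref{int}, its contribution is at most $c_\theta\cE(U_{8r})$.
\end{proof}

\section{An approximation scheme and H\"older estimates}\label{s3}
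We now write $u_m,S_m,V_m,G_m$ for the quantities associated with \eqref{reg}, and $u$ for the solution of \eqref{eq}.

\subsection{An approximation scheme}
Let $g_m=|\nabla V_m|$, and extend $g_m$ and $G_m$ by zero outside $\Omega$. Consider a ball $B_r(x)$ that meets $\Omega$. Either $B_{2r}(x)\subset\Omega$, or there is $z\in\partial\Omega$ with $|x-z|<2r$. In the second case $\Omega\cap B_r(x)\subset U_{3r}(z)$ and $U_{24r}(z)\subset B_{36r}(x)$. By \eqref{int} and Proposition \ref{bdry}, for every $\eps>0$ and all $r\leq r_\eps$ (with a new $r_\eps$) we have
\begin{equation}\label{all}
\av{g_m^2}_{B_r(x)}\leq\eps\av{g_m^2}_{B_{36r}(x)}+c_\eps r^{-n}\cE(U),
\end{equation}
where $U\subset\Omega\cap B_{36r}(x)$ is $B_{2r}(x)$ or $U_{24r}(z)$.

\begin{proof}[Proof of Theorem \ref{teo1}]
Testing \eqref{reg} with $u_m$ gives $\int_\Omega|V_m|^2=\int_\Omega f\cdot u_m$. By \eqref{growth} and the Korn and Poincar\'e inequalities in $W_0^{1,p_1}(\Omega)$,
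\begin{equation}\label{energy}
\int_\Omega|V_m|^2\leq c\left(1+\|f\|_{s_0}^{s_0}\right).
\end{equation}
Take $\eps=1/2$ and $r=r_{1/2}$ in \eqref{all}. Then $\cE(U)\leq c\int_{B_{36r}(x)}G_m$. We integrate over $x\in\R^n$. Since $g_m\in L^2$ by Lemma \ref{H2}, the first term on the right can be absorbed, and we obtain
\[
\int_\Omega|\nabla V_m|^2\leq c\int_\Omega G_m .
\]
If $p$ is constant, this and \eqref{energy} give $\|V_m\|_{W^{1,2}}^2\leq c(1+\|f\|_{s_0}^{s_0})$. If $p$ is not constant, we use the Gagliardo--Nirenberg inequality
\[
\int_\Omega|V_m|^{2+1/n}\leq c\|V_m\|_{W^{1,2}}^{1/2}\|V_m\|_{L^2}^{3/2+1/n}
\]
and absorb once more. In both cases $V_m$ is bounded in $W^{1,2}(\Omega)$, uniformly in $m$.

Along a subsequence, $V_m\to V_\infty$ weakly in $W^{1,2}(\Omega)$ and almost everywhere. As $m\to\infty$, the radial homeomorphisms $V_{p(x)}$ converge locally uniformly to $\cV(x,\cdot)$, and so do their inverses. Hence $Du_m\to E$ and $S_m\to\cS(x,E)$ almost everywhere, where $\cV(x,E)=V_\infty$. By \eqref{growth}, both convergences hold in $L^1(\Omega)$. Moreover, along a further subsequence, $u_m$ converges weakly in $W_0^{1,p_1}(\Omega)$ to a solenoidal field $v$ with $Dv=E$. Since $|E|^{p(x)}\leq c(1+|V_\infty|^2)$, (V1) gives $v\in W_0^{1,p(\cdot)}(\Omega)$. Passing to the limit in \eqref{reg}, we see that $v$ is a weak solution of \eqref{eq}. By uniqueness $v=u$, so $\cV(\cdot,Du)=V_\infty$. The estimates follow by lower semicontinuity.
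\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $V=\cV(\cdot,Du)$, $S=\cS(\cdot,Du)$ and $a=(\delta^2+|Du|^2)^{(p(x)-2)/2}$. Since $\delta>0$, both $Du$ and $S$ are $C^1$ functions of the pair $(p(x),V)$. We apply the chain rule on almost every line parallel to an axis. As in Lemma \ref{point}, it gives
\[
a^{1/2}|\nabla Du|+a^{-1/2}|\nabla S|\leq c\big(|\nabla V|+(1+|V|)^{1+1/(2n)}\big)\in L^2(\Omega).
\]
As $a^{\pm1/2}\leq c(1+|V|)$, we get $Du,S\in W^{1,1}(\Omega)$. Also $a^{-1}|f|^2\leq c(1+|V|^2+|f|^{s_0})$. The claim follows from \eqref{hess} and $\nabla\pi=\dv S+f$.
\end{proof}

\subsection{H\"older estimates}

\begin{proof}[Proof of Theorem \ref{teo2}]
Let $t=2n/(n+2)$. The Sobolev--Poincar\'e inequality on $U$ turns \eqref{all} into
\[
\av{g_m^2}_{B_r(x)}\leq\eps\av{g_m^2}_{B_{36r}(x)}+c_\eps\av{g_m^t}_{B_{36r}(x)}^{2/t}+c_\eps\av{G_m}_{B_{36r}(x)}
\]
for all $x\in\R^n$ and $r\leq r_\eps$. By the uniform $W^{1,2}$ bound, Sobolev's inequality and $s>s_0$, the functions $G_m$ are bounded in $L^\nu$ for some $\nu=\nu(n,s,s_0)>1$.

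We use Gehring's lemma in the form of Giaquinta and Modica \cite[Chapter V, Proposition 1.1]{Gia}. It states that such an inequality, with $\eps$ below a dimensional threshold, implies a local bound for $g_m$ in $L^{2+\eps_1}$ in terms of $\|g_m\|_{L^2}$ and $\|G_m\|_{L^\nu}$. Here $\eps_1>0$ depends only on $n$, $c_\eps$ and $\nu$. The lemma is stated for concentric cubes of ratio $2$; a covering reduces our inequality to that case, because $\eps$ is at our disposal. Thus $V_m$ is bounded in $W^{1,2+\eps_1}(\Omega)$, and the first assertion follows in the limit.

Let $n=2$. Then $\cV(\cdot,Du)$ is H\"older continuous in $\overline\Omega$. If $\delta>0$, the strain and the stress are $C^1$ functions of $(p(x),\cV)$. If $\delta=0$, then $p$ is constant and they are locally H\"older continuous functions of $\cV$. Hence $Du$ and $\cS(\cdot,Du)$ belong to $C^{0,\beta}(\overline\Omega)$ for some $\beta$, and we may assume that $0<\beta\leq1-2/s$. In particular $\nabla u,\pi\in L^2(\Omega)$. Let $U$ be a ball of radius $r$ in $\Omega$, or a patch $U_r$. We apply \eqref{korn} and \eqref{necas} with $\psi(\tau)=\tau^2$, subtracting the mean of the stress. This gives, with a constant $C$ independent of $U$,
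\[
\int_U|\nabla u-\av{\nabla u}_U|^2+|\pi-\av\pi_U|^2\leq Cr^{2+2\beta}+Cr^2\int_U|f|^2\leq Cr^{2+2\beta}.
\]
Campanato's characterization of H\"older spaces concludes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
By Theorem \ref{teo1} and Sobolev's inequality, $\cV(\cdot,Du)\in L^{2n/(n-2)}(\Omega)$. Since $|Du|^{p(x)}\leq c(1+|\cV(x,Du)|^2)$, we have $Du\in L^{t(\cdot)}(\Omega)$ with the Lipschitz exponent $t=np/(n-2)$. By (V1), $u\in W_0^{1,t(\cdot)}(\Omega)$. If $\underline p>n-2$, then $\min t>n$, and (V3) gives the H\"older exponent $1-n/t(x)=1-(n-2)/p(x)$.
\end{proof}

\end{document}
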